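\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\oQ}{\overline Q}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Singularities of elastic M\"obius bands]
{Singularities of elastic M\"obius bands and integrability of the Sadowsky equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently narrow M\"obius band minimizing the Kirchhoff energy has a point of infinite curvature on its edge. For every width, minimizers are analytic away from finitely many rulings, contain no planar region, and belong to $W^{2,p}$ for $p<5$. For narrow bands this exponent is sharp. The proof rests on a new first integral, which shows that the Sadowsky equations are completely integrable. We also prove that the classical variational problem of Sadowsky has a solution, and that every solution has the axis of symmetry and the jump of curvature that he predicted in 1930.
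\end{abstract}

\maketitle

\section{Introduction}

A strip of paper whose ends are glued after a half-twist takes a definite shape. The problem of describing this shape was posed by Sadowsky in 1930 \cite{Sad1,Sad2}. If the strip is $S_\e=(0,\ell)\times(-\e/2,\e/2)$, one has to minimize the Kirchhoff energy
$$
E_\e(u)=\frac1\e\int_{S_\e}|\Pi_u|^2\,dx
$$
among the $W^{2,2}$-isometries $u:S_\e\to\R^3$ that close up to a M\"obius band. Here $\Pi_u$ is the second fundamental form. For a band of vanishing width Sadowsky proposed the functional
\begin{equation}\label{sad}
\int_0^\ell\frac{(\kappa^2+\tau^2)^2}{\kappa^2}\,ds,
\end{equation}
where $\kappa$ and $\tau$ are the curvature and the torsion of the centerline. Wunderlich \cite{Wu} found the corresponding expression for positive width. Freddi, Hornung, Mora, and Paroni proved that the $\Gamma$-limit of $E_\e$ is the convexification $E$ of \eqref{sad}, first for free ends \cite{FHMP16} and then under boundary conditions that include those of a M\"obius band \cite{FHMP}; see also \cite{KF,Sav}. As for the shape of minimizers, it is shown in \cite{FHMP}, under a regularity assumption, that the centerline is not planar.

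Much more has been predicted. Sadowsky took for granted that the band is invariant under a half-turn. From this and from an experiment on a model he concluded that the curvature jumps at a point of the axis, where the rulings make an angle of $45^\circ$ with the centerline and enclose a planar triangle \cite{Sad2}. Starostin and van der Heijden \cite{SH07,SH15} solved the equations for positive width numerically, with the symmetry imposed. They found a nearly flat triangle, and a point of the edge where the energy density diverges. Audoly and van der Heijden \cite{AH} described this singularity by matched asymptotic expansions.

On the rigorous side, Hornung \cite{Ho} proved that minimizing isometries of planar domains are smooth away from an exceptional set, which may contain planar regions. This theory was adapted to M\"obius bands in \cite{BH}, and singular stationary isometries were constructed in \cite{EH}. To our knowledge, it was not known whether a minimizing M\"obius band is actually singular. Topology does not force this, since real analytic developable M\"obius bands exist \cite{Wu}.

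In this paper we prove that it is singular whenever it is narrow enough (Theorem~\ref{narrow}). We also determine the nature of the singularity. For every width, and also for arbitrary clamped ends, a minimizer is analytic away from finitely many rulings and has no planar region. At a singular point the curvature blows up along the edge like $(|\log d|/d)^{1/3}$, where $d$ is the distance from the point (Theorem~\ref{regularity}). For vanishing width we show that \eqref{sad} attains its minimum among M\"obius bands with $\kappa\ge0$ on $(0,\ell)$, as in the Frenet description used by Sadowsky. Every minimizer has the symmetry, the jump of curvature, and the angle that he predicted (Theorem~\ref{classical}).

The main difficulty is the following. The curvature of a M\"obius band has to change sign. It can do so smoothly if the twisting moment is small at that point, and no local argument excludes this: it happens, for instance, in a ribbon bent into a figure eight. One has to know that the solutions issuing from such a point cannot close up to a minimizing M\"obius band. We obtain this global information from a new first integral of the Euler--Lagrange equations of \eqref{sad}, which makes them completely integrable (Theorem~\ref{integrable}). As far as we know, integrability had been established only for special classes of solutions, namely the force-free strips and the momentum strips of Chubelaschwili and Pinkall \cite{CP}; see also \cite{SH18}. The new integral turns the equations into a system of Toda type, to which the maximum principle applies.

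We do not prove that minimizers are unique, that minimizers of $E$ or of $E_\e$ have only one singular point or are symmetric, or that wide bands are singular. As in \cite{FHMP}, self-intersections are allowed and the number of half-twists is only required to be odd.\bigskip

\noindent{\bf Plan of the paper.} The results are stated in Section~\ref{setting}, and the equilibrium equations are derived in Section~\ref{equations}. Section~\ref{integ} is devoted to the first integral, which is applied to infinitesimal M\"obius bands in Section~\ref{infinitesimal}. Sections~\ref{reg} and~\ref{last} concern bands of positive width.\bigskip

\noindent{\bf Notation.} We set $w=\e/2$. A function $f$ on $\R$ is \emph{antiperiodic} if $f(s+\ell)=-f(s)$. We write $f\sim g$ if $f/g\to1$. The letters $c$ and $C$ denote positive constants.

\section{Setting of the problem and main results}\label{setting}

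\subsection{Ribbons of positive width}
Let $\cM_\e$ be the class of isometric immersions $u:\R\times(-w,w)\to\R^3$, of class $W^{2,2}$ on bounded sets, such that
$$
u(x_1+\ell,x_2)=u(x_1,-x_2).
$$
We also consider clamped ribbons. Given $\bar y\in\R^3$ with $|\bar y|<\ell$ and orthonormal vectors $\bar d_1,\bar d_2$, let $\cA_\e$ be the class of $W^{2,2}$-isometries of $S_\e$ such that
$$
u(0,x_2)=x_2e_2,\quad \partial_1u(0,x_2)=e_1,\quad u(\ell,x_2)=\bar y+x_2\bar d_2,\quad \partial_1u(\ell,x_2)=\bar d_1.
$$
By the direct method $E_\e$ attains its minimum on each of these classes, if nonempty. For the M\"obius data $(\bar y,\bar d_1,\bar d_2)=(0,e_1,-e_2)$ the two problems are equivalent, see Remark~\ref{same}. A \emph{ruling} of $u$ is a segment that joins the two long sides and on which $\nabla u$ is constant.

\subsection{Infinitesimal ribbons}
A \emph{framed curve} is a curve $y$ together with a positively oriented orthonormal frame $d=(d_1,d_2,d_3)$, locally of class $W^{1,2}$, such that
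\begin{equation}\label{frame}
y'=d_1,\qquad d_1'=-\kappa d_3,\qquad d_2'=\tau d_3,\qquad d_3'=\kappa d_1-\tau d_2 .
\end{equation}
Let $\cM_0$ be the class of framed curves on $\R$ such that $y$ is $\ell$-periodic and $d_2,d_3$ are antiperiodic. Then $\tau$ is periodic and $\kappa$ is antiperiodic. On $\cM_0$ we consider the extended and the classical Sadowsky functional,
$$
E(y,d)=\int_0^\ell\oQ(\kappa,\tau)\,ds,\qquad E_+(y,d)=\int_0^\ell Q_+(\kappa,\tau)\,ds,
$$
where
$$
\oQ=\begin{cases}(\kappa^2+\tau^2)^2/\kappa^2&\text{if }|\kappa|>|\tau|,\\ 4\tau^2&\text{if }|\kappa|\le|\tau|,\end{cases}
\qquad
Q_+=\begin{cases}(\kappa^2+\tau^2)^2/\kappa^2&\text{if }\kappa>0,\\ 0&\text{if }\kappa=\tau=0,\\ +\infty&\text{otherwise.}\end{cases}
$$
These densities are the squares of the gauges of the convex hull of $\{\kappa^2+\tau^2\le|\kappa|\}$ and of the disc $\{\kappa^2+\tau^2\le\kappa\}$, respectively. In particular they are convex, lower semicontinuous, and not smaller than $\kappa^2+\tau^2$.

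From \cite[Theorem~2.4]{FHMP} we use that $\cM_\e\ne\varnothing$ for small $\e$ and that
\begin{equation}\label{recovery}
\limsup_{\e\to0}\,\min_{\cM_\e}E_\e\le\min_{\cM_0}E .
\end{equation}

\subsection{Statement of the main results}

\begin{theorem}\label{regularity}
Let $\e>0$ and let $u$ minimize $E_\e$ on $\cM_\e$ or on $\cA_\e$. There are finitely many rulings (per period) outside of which $u$ is real analytic up to the boundary and $\Pi_u\ne0$. Each of these rulings $L$ is of one of two types:
\begin{enumerate}
\item[(i)] {\rm(regular)} $u$ is real analytic near $L$, up to the boundary;
\item[(ii)] {\rm(singular)} $u$ is of class $C^2$ near $L$ except at one endpoint $a$ of $L$, and there is $c>0$ such that
$$
|\Pi_u(x)|\sim c\,\bigg(\frac{\big|\log|x-a|\big|}{|x-a|}\bigg)^{1/3}\quad\text{as $x\to a$ along the long side.}
$$
\end{enumerate}
Moreover, $u\in W^{2,p}(S_\e;\R^3)$ for all $p<5$, and $u\in W^{2,5}(S_\e;\R^3)$ if and only if no ruling is singular.
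\end{theorem}

\begin{theorem}\label{narrow}
There exist $\e_0,c>0$, depending only on $\ell$, such that for $\e<\e_0$ every minimizer of $E_\e$ on $\cM_\e$ has a singular ruling, and
$$
\min_{\cM_\e}E_\e\ge\min_{\cM_0}E+c\,\e .
$$
\end{theorem}

\begin{theorem}\label{classical}
The functional $E_+$ attains a finite minimum on $\cM_0$. Every minimizer has the following properties:
\begin{enumerate}
\item[(i)] $\kappa$ and $\tau$ extend from $(0,\ell)$ to analytic functions on $[0,\ell]$, and $\kappa>0$ on $[0,\ell]$;
\item[(ii)] $\kappa(0^+)=-\kappa(0^-)=|\tau(0)|>0$;
\item[(iii)] the half-turn about the line $y(0)+\R d_2(0)$ maps $y(s)$ to $y(\ell-s)$ for every $s$, and this line coincides with $y(\ell/2)+\R d_3(\ell/2)$.
\end{enumerate}
\end{theorem}

The rulings of an infinitesimal ribbon are parallel to $\tau d_1+\kappa d_2$, so (ii) gives the angle of $45^\circ$. For the extended functional we prove the following statement, on which Theorem~\ref{narrow} is based.

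\begin{theorem}\label{extended}
For every minimizer of $E$ on $\cM_0$ the function $\tau$ is continuous. Moreover, there is a point $s_0$ with $\tau(s_0)\ne0$ such that neither $\kappa\ge|\tau|$ nor $\kappa\le-|\tau|$ holds a.e.\ in any neighborhood of $s_0$.
\end{theorem}

\section{Equilibrium equations}\label{equations}

\subsection{Reduction to the centerline}
For $|\xi|\le1$ we set
$$
G(\xi)=\frac{\xi}{\artanh\xi}=\int_0^1(1+\xi)^t(1-\xi)^{1-t}\,dt .
$$
This function is even and continuous, with $G(0)=1$ and $G(\pm1)=0$. It is analytic in $(-1,1)$, where $G''<0$ by the integral formula. Moreover,
\begin{equation}\label{G}
G-\xi G'=\frac{G^2}{1-\xi^2},\qquad G'(\xi)\to\mp\infty\quad\text{as }\xi\to\pm1 .
\end{equation}
For $\xi=\pm1$ we set $\kappa^2/G(\xi)=0$ if $\kappa=0$, and $\kappa^2/G(\xi)=+\infty$ otherwise. Then $\kappa^2/G(\xi)$ is convex and lower semicontinuous in $(\kappa,\xi)$.

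We need Wunderlich's formula \cite{Wu} for arbitrary deformations of finite energy.

\begin{lemma}\label{ruled}
Let $u\in\cA_\e$ or $u\in\cM_\e$. There exist a framed curve and a Lipschitz function $\eta$, with $\tau=\eta\kappa$ and $\xi:=w\eta'\in[-1,1]$, such that
\begin{equation}\label{rep}
u(\Phi(s,t))=y(s)+t\big(d_2(s)+\eta(s)d_1(s)\big),\qquad\Phi(s,t):=(s+t\eta(s),t).
\end{equation}
In the first case $\eta(0)=\eta(\ell)=0$ and $(y,d_1,d_2)$ takes the prescribed boundary values. In the second case $\eta$ is antiperiodic and $(y,d)\in\cM_0$. With $k:=(1+\eta^2)\kappa$ we have
\begin{equation}\label{wund}
|\Pi_u\circ\Phi|=\frac{|k|}{1+t\eta'},\qquad E_\e(u)=\int_0^\ell\frac{k^2}{G(\xi)}\,ds .
\end{equation}
Conversely, all such data for which the integral is finite define an element of $\cA_\e$ or $\cM_\e$, respectively.
\end{lemma}

\begin{proof}
If $u\in\cA_\e$, we extend it affinely beyond the short sides. Let $O$ be the open set on which $\nabla u$ is locally constant. We use the following structure theorem \cite{Pa,MP,Ho2}. On every rectangle $\nabla u$ is continuous, and each point outside $O$ lies on a unique segment with endpoints on the boundary along which $\nabla u$ is constant.

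Call $x$ \emph{good} if $\nabla u(x)$ is not in the countable set $\nabla u(O)$. On a connected set without good points $\nabla u$ is constant, so good points exist. The segment through a good point consists of good points. In the clamped case it therefore stays in $\overline{S_\e}$. In the periodic case its length is at most the diameter of the image of $u$. Taking a long rectangle, we see that in both cases it is a ruling, of the form $t\mapsto(s+t\eta(s),t)$.

These rulings are disjoint, so $\eta$ is $1/w$-Lipschitz on its domain. In the clamped case this remains true if we set $\eta(0)=\eta(\ell)=0$. In the periodic case $\eta$ is antiperiodic by uniqueness. We extend $\eta$ by continuity to the closure of its domain, and affinely to the complementary intervals. Then $\Phi$ is a homeomorphism of the strip, bi-Lipschitz away from the long sides, with Jacobian $1+t\eta'$. No good point lies over a complementary interval. Hence $\nabla u\circ\Phi=(d_1|d_2)$ depends only on $s$. It is of class $W^{1,2}$, and \eqref{rep} holds.

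Differentiating \eqref{rep} in $s$ gives $d_2'=-\eta d_1'$, hence \eqref{frame} with $\tau=\eta\kappa$. By the chain rule
\begin{equation}\label{Pi}
\Pi_u\circ\Phi=-\frac{\kappa}{1+t\eta'}\,(1,-\eta)\otimes(1,-\eta),
\end{equation}
and integration in $t$ gives \eqref{wund}. Conversely, if $u$ is defined by \eqref{rep}, then $\nabla u\circ\Phi=(d_1|d_2)$ and the same computation applies.
\end{proof}

\begin{remark}\label{same}
An antiperiodic $\eta$ has a zero. Hence, up to a translation in $x_1$ and a rigid motion, the elements of $\cM_\e$ are the extensions of the elements of $\cA_\e$ with M\"obius data.
\end{remark}

\subsection{Euler--Lagrange equations}
Along a framed curve we consider a constant force $n\in\R^3$ and a moment $m(s)\in\R^3$ such that $m'=n\times d_1$. The components $m_i=m\cdot d_i$ and $n_i=n\cdot d_i$ satisfy
\begin{equation}\label{balance}
\begin{aligned}
m_1'&=-\kappa m_3,& m_2'&=n_3+\tau m_3,& m_3'&=-n_2+\kappa m_1-\tau m_2,\\
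n_1'&=-\kappa n_3,& n_2'&=\tau n_3,& n_3'&=\kappa n_1-\tau n_2 .
\end{aligned}
\end{equation}
On a curve in $\cM_0$ the vector $m=m(0)+n\times(y-y(0))$ is periodic. Thus $m_1,n_1$ are periodic, the other four components are antiperiodic, and $\int_0^\ell n_1\,ds=0$.

\begin{lemma}\label{rigid}
If $\{\kappa\ne0\}$ has positive measure and $m_1=m_2=0$ a.e.\ on this set, then $m\equiv0$ and $n=0$.
\end{lemma}

\begin{proof}
The derivative of an absolutely continuous function vanishes a.e.\ on its zero set. A.e.\ on $\{\kappa\neq0\}$ we thus obtain successively $m_3=0$, $n\times d_1=m'=0$, and $n\times d_3=0$.
\end{proof}

Since $|y(\ell)-y(0)|<\ell$, the set $\{\kappa\neq0\}$ has positive measure in all our problems. The equations below are known for smooth solutions \cite{Sad2,SH15} and for minimizers of $E$ \cite{FHMP}. We need a form that holds also where the densities degenerate.

\begin{proposition}\label{EL}
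{\rm(a)} For every minimizer of $E$, or of $E_+$, there exist $m,n$ as above such that, a.e.\ in $(0,\ell)$, the pair $(\kappa,\tau)$ maximizes $\tau m_1+\kappa m_2-\frac12Q(\kappa,\tau)$. Here $Q=\oQ$ or $Q=Q_+$, respectively.

{\rm(b)} For every minimizer of $E_\e$ there exist $m,n$ as above and an absolutely continuous function $\nu$ with the following properties. If $z:=(m_2+\eta m_1)/(1+\eta^2)$, then a.e.
\begin{gather}
k=zG(\xi),\qquad \tfrac12z^2G(\xi)+\nu\xi=h:=\max_{|\alpha|\le1}\big(\tfrac12z^2G(\alpha)+\nu\alpha\big),\label{max}\\
w\nu'=\kappa(2\eta z-m_1),\qquad(1+\eta^2)z'=n_3+\frac{\xi}{w}(m_1-2\eta z).\label{nuz}
\end{gather}
Moreover, $h+n_1$ is constant. In the case of $\cM_\e$ the function $\nu$ is antiperiodic and the equations hold on $\R$.
\end{proposition}

\begin{proof}
We use the multiplier rule in the following form \cite[Theorem~6.1.1]{Cl}. Let $v$ minimize a $C^1$ function $f_0$ on a closed convex subset $D$ of a Banach space, under finitely many $C^1$ constraints $f_i=0$. Then there are $\lambda_0\in\{0,1\}$ and $\lambda_i\in\R$, not all zero, such that $\sum_{i\ge0}\lambda_if_i'(v)(\tilde v-v)\ge0$ for all $\tilde v\in D$.

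Fix $(y,d)(0)$. The value $(y,d)(\ell)$ depends smoothly on $(\kappa,\tau)\in L^1$, and prescribing it amounts to six constraints. A variation $\delta\omega=\delta\tau\,d_1+\delta\kappa\,d_2$ rotates $d(\ell)$ by $\int\delta\omega$ and moves $y(\ell)$ by $\int\delta\omega\times(y(\ell)-y)$. The six multipliers therefore contribute $-\int(m_1\delta\tau+m_2\delta\kappa)$, where $m=m(\ell)+(y(\ell)-y)\times n$.

(a) We minimize $\frac12\int e$ over $(\kappa,\tau,e)\in L^1$ with $e\ge Q(\kappa,\tau)$. It follows that $(\kappa,\tau)$ maximizes $\tau m_1+\kappa m_2-\frac12\lambda_0Q$ on $\{Q<\infty\}$ a.e. If $\lambda_0=0$, then $m_1=m_2=0$ where $\kappa\ne0$, and all the multipliers vanish by Lemma~\ref{rigid}. Hence $\lambda_0=1$.

(b) We minimize $\frac12\int(1+\eta^2)^2e$ over $(\kappa,\xi,e)\in L^1$ with $|\xi|\le1$ and $e\ge\kappa^2/G(\xi)$, where $\eta'=\xi/w$ and $\tau=\eta\kappa$. There is the further constraint $\eta(0)+\eta(\ell)=0$, whose multiplier we call $-w\nu(\ell)$. The value $\eta(0)$ is zero for $\cA_\e$ and is a further variable for $\cM_\e$. Define $\nu$ by $w\nu'=2\lambda_0\eta(1+\eta^2)e-\kappa m_1$. After an integration by parts the multiplier rule reads
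$$
\int_0^\ell\Big(\frac{\lambda_0}2(1+\eta^2)^2\delta e-(m_2+\eta m_1)\,\delta\kappa-\nu\,\delta\xi\Big)ds\ge w\big(\nu(0)+\nu(\ell)\big)\delta\eta(0).
$$
Thus $\nu(\ell)=-\nu(0)$ for $\cM_\e$, and a.e.\ the pair $(k,\xi)$ maximizes $zk+\nu\xi-\frac12\lambda_0k^2/G(\xi)$ on the set where $k^2/G(\xi)$ is finite.

If $\lambda_0=0$, then $z=\nu=0$ a.e.\ on $\{\kappa\ne0\}$. The equation for $\nu$ gives $m_1=m_2=0$ there, and again all the multipliers vanish. Hence $\lambda_0=1$, which gives \eqref{max} and the first equation in \eqref{nuz}. The second one follows from \eqref{balance}.

Finally, $h$ is absolutely continuous. For a.e.\ $s_1$ the function $h-\frac12z^2G(\xi(s_1))-\nu\xi(s_1)$ has a minimum at $s_1$. Therefore $h'=kz'+\xi\nu'=\kappa n_3=-n_1'$.
\end{proof}

We now make (a) explicit; compare the inverted constitutive law of \cite{NA}. Let
$$
k_\pm=\tfrac12\Big(m_2\pm\sqrt{m_1^2+m_2^2}\Big),\qquad N=\max\{k_+,-k_-\}.
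$$
Then $k_+$ and $N$ are the support functions of $\{Q_+\le1\}$ and $\{\oQ\le1\}$.

For $E_+$ we get $(\tau,\kappa)=\nabla(k_+^2/2)$. This is a Lipschitz function of $(m_1,m_2)$, being positively $1$-homogeneous and smooth away from the origin. Where $k:=k_+$ is not zero, it can be written as
\begin{equation}\label{law}
\kappa=\frac k{1+\eta^2},\qquad\tau=\eta\kappa,\qquad m_1=2k\eta,\qquad m_2=k(1-\eta^2).
\end{equation}
For $E$ we get $(\tau,\kappa)\in\partial(N^2/2)$, and
\begin{equation}\label{N}
\tau m_1+\kappa m_2=\oQ(\kappa,\tau)=N^2 .
\end{equation}
In particular, $\tau=\frac12Nm_1(m_1^2+m_2^2)^{-1/2}$ is continuous, with $\tau=0$ where $N=0$. Where $N>0$ and $\pm\kappa\ge|\tau|$, the relations \eqref{law} hold with $k=\pm N$. This is the case wherever $\pm m_2>0$.

In both problems the maximum value in (a) has derivative $\tau m_1'+\kappa m_2'=-n_1'$, by the argument used for $h$. Hence
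\begin{equation}\label{H}
H:=\tfrac12k_+^2+n_1,\quad\text{respectively}\quad H:=\tfrac12N^2+n_1,\quad\text{is constant.}
\end{equation}

\section{Integrability of the Sadowsky equations}\label{integ}

By the \emph{Sadowsky equations} we mean the analytic system \eqref{balance}, \eqref{law} with $k\ne0$. It is the Lie--Poisson system on $\mathfrak{se}(3)^*$ with Hamiltonian $H=k^2/2+n_1$, where $k=k_+$ or $k=k_-$. The Casimir functions are $|n|^2$ and $M:=m\cdot n$. The generic symplectic leaves have dimension four, so one more integral is needed for complete integrability. We set
$$
\rho=k\eta=\frac{m_1}2,\qquad X=n_2-k\rho,\qquad U(\rho)=\frac{\rho^4}4-H\rho^2+M\rho .
$$

\begin{theorem}\label{integrable}
The function
$$
K=X^2+\tfrac14k^2m_3^2+U(\rho)
$$
is a first integral of the Sadowsky equations, functionally independent of $H$, $M$, and $|n|^2$. Hence the equations are completely integrable.
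\end{theorem}

\begin{proof}
We introduce a new variable $\lambda$ by $ds=(1+\eta^2)\,d\lambda$, and denote $d/d\lambda$ by a dot. Since $m_2=k-\rho^2/k$ and $\kappa m_1-\tau m_2=k\rho$, the equations give
\begin{equation}\label{sys}
\dot k=n_3,\quad\dot\rho=-\tfrac12km_3,\quad\dot m_3=-(1+\eta^2)X,\quad\dot X=\tfrac12k^2m_3,\quad\dot n_3=kn_1-\rho n_2 .
\end{equation}
Substituting $n_1=H-k^2/2$ and $n_2=X+k\rho$ in $M=2\rho n_1+m_2n_2+m_3n_3$, we find
\begin{equation}\label{U}
m_2X+m_3n_3=\rho^3-2H\rho+M=U'(\rho).
\end{equation}
Therefore
$$
\frac d{d\lambda}\Big(X^2+\frac{k^2m_3^2}4\Big)=\frac{km_3}2\big(2kX+m_3n_3-k(1+\eta^2)X\big)=-\dot\rho\,U'(\rho),
$$
so $K$ is constant. At points where $\rho=m_3=0$, the Jacobian of $(H,K,|n|^2,M)$ with respect to $(n_1,n_2,n_3,m_3)$ is $4n_2n_3^2$. By analyticity the four functions are independent on a dense open set.
\end{proof}

We note that in the variable $s$ the equations \eqref{sys} give $m_3'=-X$ and
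\begin{equation}\label{hill}
m_3''+\tfrac12(\kappa^2+\tau^2)\,m_3=0 .
\end{equation}

\begin{proposition}\label{toda}
Let $k>0$ and $\psi:=k+i\rho=re^{i\theta}$ with $|\theta|<\pi/2$, so that $\eta=\tan\theta$. Let $Z:=H-r^2/4+i(X+k\rho/2)$ and let $\Xi$ be the constant $|n|^2-H^2-K$. Then
\begin{gather}
\Xi=\dot\psi^2-Z\psi^2+iM\psi,\label{Xi}\\
\ddot\theta=\frac{\Xi\sin2\theta}{r^2}+\frac{M\cos\theta}{2r},\qquad
\frac{d^2}{d\lambda^2}\log r=-\frac{\Xi\cos2\theta}{r^2}+\frac{M\sin\theta}{2r}-\frac{r^2}4,\label{td}\\
\ddot r=Hr-\frac{r^3}2+r\dot\theta^2-\frac M2\sin\theta .\label{radial}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{sys}, the imaginary part of the right-hand side of \eqref{Xi} is $k(U'(\rho)-m_2X-m_3n_3)=0$. Its real part is
$$
n_3^2+(n_2^2-X^2)+(n_1^2-H^2)-\tfrac14k^2m_3^2-U(\rho)=\Xi .
$$
From \eqref{sys} and \eqref{U} we also have $\ddot k=k(H-k^2/2)-\rho X-k\rho^2$ and $\ddot\rho=kX-U'(\rho)/2$, that is,
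\begin{equation}\label{psi}
\ddot\psi=(Z-r^2/4)\psi-iM/2 .
\end{equation}
The radial component of \eqref{psi} is \eqref{radial}. Eliminating $Z$ between \eqref{Xi} and \eqref{psi} we obtain
\begin{equation}\label{logpsi}
\frac{d^2}{d\lambda^2}\log\psi=-\frac\Xi{\psi^2}+\frac{iM}{2\psi}-\frac{|\psi|^2}4,
\end{equation}
which is \eqref{td}.
\end{proof}

\begin{remark}
In the variables $\log\psi$ and $-\log\bar\psi$, equation \eqref{logpsi} is a complex form of the two-particle Toda chain with the boundary terms of Sklyanin \cite{Sk}. For $M=0$, equation \eqref{psi} has the form of the equation of equivariant Willmore tori, see \cite{He}. We do not use these facts.
\end{remark}

We now study the solutions that join two smooth inflection points.

\begin{definition}
An \emph{arch} is a solution of the Sadowsky equations on a bounded interval $(a,b)$ such that, at both endpoints, $k$ and $\eta$ tend to zero and $n_3$ has a nonzero limit.
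\end{definition}

\begin{lemma}\label{arch}
Every arch has the following properties:
\begin{enumerate}
\item[(i)] if $M=0$, then $\tau\equiv0$;
\item[(ii)] if $M\ne0$, then $m_3$ has exactly one zero in $[a,b]$;
\item[(iii)] if $H>0$ and $|\eta|\le1$, then $\int_a^bk^2\,ds\ge4\pi(\sqrt2-1)\sqrt{2H}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reversing $d_2$ and $d_3$ changes the sign of $k$. A reflection of $\R^3$ changes the signs of $\tau,m_1,m_3,n_2$, and hence that of $M$. We may therefore assume that $k>0$ and $M\le0$. Evaluating \eqref{Xi} at an endpoint we get $\Xi=n_3(a)^2>0$.

Recall that $\theta$ vanishes at the endpoints. If $M=0$, then by \eqref{td} it has no positive maximum and no negative minimum. This proves (i). If $M<0$, then $\ddot\theta<0$ wherever $\theta\le0$. Hence $\theta>0$ and $\rho>0$ in the interior.

\smallskip
(ii) At the endpoints $m_3n_3=M\ne0$. By \eqref{hill} the zeros of $m_3$ are simple. By \eqref{sys} they are the critical points of $\rho$, which are thus nondegenerate. Since $\rho$ is positive and vanishes at the endpoints, it suffices to show that it has no interior local minimum. Suppose that $\lambda_2$ is one.

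From $k=r\cos\theta$, $\rho=r\sin\theta$, and \eqref{td} we compute
$$
\frac{d^2}{d\lambda^2}\log k=-\frac\Xi{r^2}-\frac{\dot\theta^2}{\cos^2\theta}-\frac{r^2}4,\qquad
\frac{d^2}{d\lambda^2}\log\rho=\frac\Xi{r^2}-\frac{|M|}{2\rho}-\frac{\dot\theta^2}{\sin^2\theta}-\frac{r^2}4 .
$$
Reversing the parameter if necessary, we may assume that $\dot k(\lambda_2)\ge0$. Then $\dot\theta(\lambda_2)\le0$, and by the first formula $k$ is increasing up to $\lambda_2$. The second formula gives $\Xi>|M|r^2/(2\rho)\ge|M|k$ at $\lambda_2$. Hence $|M|k<\Xi$ for all $\lambda\le\lambda_2$, and \eqref{td} yields
\begin{equation}\label{push}
\ddot\theta>\frac{\Xi}{k^2}\,g(\theta)\quad\text{for }\lambda\le\lambda_2,\qquad g(\theta):=\cos^2\theta\,\big(\sin2\theta-\tfrac12\big).
\end{equation}

There is a local maximum point $\lambda_1<\lambda_2$ of $\rho$ with $\rho(\lambda_1)>\rho(\lambda_2)$. At critical points of $\rho$ we have $\ddot\rho=k(1+\eta^2)X/2$, so $X(\lambda_1)<0<X(\lambda_2)$.

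Assume first that $\theta\le\pi/4$ at both points. Then $m_2\ge0$ there, and \eqref{U} gives $U'(\rho(\lambda_1))\le0\le U'(\rho(\lambda_2))$. This is impossible, because $U'$ is convex on $[0,\infty)$ and $U'(0)=M<0$.

Hence $\theta$ reaches $\pi/4$ for the first time at some $\lambda_3<\lambda_2$. At this point $\dot\theta\ge0$, and $\ddot\theta>0$ by \eqref{push}. Let $\lambda_4\in(\lambda_3,\lambda_2]$ be the next zero of $\dot\theta$. On $[\lambda_3,\lambda_4]$ we can use $\theta$ as a variable, and \eqref{push} gives
$$
0\ge\dot\theta(\lambda_4)^2-\dot\theta(\lambda_3)^2>2\Xi\int_{\pi/4}^{\theta(\lambda_4)}\frac{g(\theta)}{k^2}\,d\theta .
$$
On $[\pi/4,\pi/2)$ the function $g$ changes sign once, from positive to negative, and its integral is $1/4-\pi/16>0$. Thus $\int_{\pi/4}^tg>0$ for $t\in(\pi/4,\pi/2]$. Since $k^{-2}$ is positive and decreasing, an integration by parts shows that the right-hand side above is positive. This contradiction proves (ii).

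\smallskip
(iii) Now $0\le\theta\le\pi/4$, so $\log r$ is strictly concave by \eqref{td}. Hence $r$ increases from $0$ to its maximum $R$ and then decreases to $0$. Let $F(r)=r^4/4-Hr^2$. By \eqref{radial} we have $2\ddot r+F'(r)\ge0$, so $\dot r^2+F(r)$ is nondecreasing while $r$ increases and nonincreasing afterwards. Therefore $\dot r^2\le F(R)-F(r)$. Letting $r\to0$ we also find $R^2\ge4H$. Since $k^2\,ds=r^2\,d\lambda$,
$$
\int_a^bk^2\,ds\ge2\int_0^R\frac{r^2\,dr}{\sqrt{F(R)-F(r)}}=4\int_0^1\frac{R^2t^2\,dt}{\sqrt{1-t^2}\,\sqrt{R^2(1+t^2)-4H}} .
$$
By the arithmetic-geometric mean inequality, $4\sqrt H\sqrt{R^2(1+t^2)-4H}\le R^2(1+t^2)$. The last expression is thus at least
\[
16\sqrt H\int_0^1\frac{t^2\,dt}{(1+t^2)\sqrt{1-t^2}}=8\pi\sqrt H\Big(1-\frac1{\sqrt2}\Big).\qedhere
\]
\end{proof}

\section{Infinitesimal M\"obius bands at equilibrium}\label{infinitesimal}

\begin{lemma}\label{onearch}
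Let $(y,d)\in\cM_0$ and $m'=n\times d_1$. Then the restriction of these data to an interval of length $\ell$ is not an arch.
\end{lemma}

\begin{proof}
Suppose that it is. If $M=0$, then $d_2$ is constant by Lemma~\ref{arch}\,--\,(i), which contradicts antiperiodicity. Thus $m_3$ has exactly one zero per period, say $s_1$.

Since $k\rho$ vanishes at the ends of the arch, $m_3'=k\rho-n_2$ is continuous on $\R$. Hence \eqref{hill} holds on $\R$, and $m_3$ is a first Dirichlet eigenfunction on $J=(s_1,s_1+\ell)$, with eigenvalue zero. It follows that
\begin{equation}\label{dir}
\int_J\varphi'^2\,ds\ge\frac12\int_J\kappa^2\varphi^2\,ds\qquad\text{for all }\varphi\in W^{1,2}_0(J).
\end{equation}
Since $y$ is closed, we may take $\varphi=|\gamma|$ with $\gamma=y-y(s_1)$. We have $\varphi\varphi'=\gamma\cdot d_1$, hence $|\gamma\cdot d_3|\le\varphi\sqrt{1-\varphi'^2}$. Integrating by parts,
$$
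\ell=\int_J|\gamma'|^2\,ds=\int_J\kappa\,\gamma\cdot d_3\,ds\le\int_J\Big(\frac{\kappa^2\varphi^2}4+1-\varphi'^2\Big)ds .
$$
Thus $0<\int_J\varphi'^2\le\frac14\int_J\kappa^2\varphi^2$, which contradicts \eqref{dir}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classical}]
The band made of three half-cylinders in \cite{Sad1} shows that $E_+$ is not identically infinite. Explicitly, let $a=2\ell/9$ and let $(\kappa,\tau)$ be equal to
$$
\frac\pi{2a}(\sqrt3,1),\qquad\frac\pi{4a}(\sqrt3,-1),\qquad\frac\pi{2a}(\sqrt3,1),\qquad(0,0)
$$
on consecutive intervals of lengths $a,2a,a,a/2$. This defines an element of $\cM_0$ with $E_+=15\pi^2/\ell$. Weak $L^2$ convergence of $(\kappa,\tau)$ implies uniform convergence of framed curves with fixed initial value. Hence a minimizer exists by the direct method.

Consider any minimizer on $[0,\ell]$, with $m,n$ as in Proposition~\ref{EL} and $k=k_+$. By \eqref{H} we have $k(\ell)=k(0)$. Since $m_1(\ell)=m_1(0)$ and $m_2(\ell)=-m_2(0)$, this forces
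\begin{equation}\label{ends}
m_2(0)=m_2(\ell)=0 .
\end{equation}

We claim that $k>0$ on $[0,\ell]$. Suppose that $k(s_0)=0$, that is, $m_1(s_0)=0\ge m_2(s_0)$. The system \eqref{balance} with $(\tau,\kappa)=\nabla(k_+^2/2)$ has a locally Lipschitz right-hand side. By uniqueness,
$$
\kappa=\tau=m_1=0,\qquad m_2(s)=m_2(s_0)+n_3(s_0)(s-s_0)
$$
as long as the last expression is nonpositive. Since $y$ is not straight, $n_3(s_0)\ne0$. In view of \eqref{ends}, either $n_3(s_0)>0$ and $s_0=0$, or $n_3(s_0)<0$ and $s_0=\ell$.

Thus $k>0$ in $(0,\ell)$, $k(0)=k(\ell)=0$, and $n_3(0)>0>n_3(\ell)$. As $s\to0^+$, \eqref{balance} gives $m_2\sim n_3(0)s$ and $m_1=O(s^2)$, hence $\eta=m_1/(2k)\to0$. The same holds at $\ell$. So the solution is an arch, which contradicts Lemma~\ref{onearch}. This proves the claim.

Now (i) follows from the analyticity of the equations. By \eqref{law} and \eqref{ends} we have $|\eta|=1$ at both ends, which gives (ii).

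The functions $k$, $\rho$, and $m_3^2$ take the same values at $0$ and at $\ell$, while $n_2(\ell)=-n_2(0)$. By Theorem~\ref{integrable},
$$
0=K(\ell)-K(0)=4\,k(0)\rho(0)\,n_2(0).
$$
Since $|\rho(0)|=k(0)>0$, we get $n_2(0)=n_2(\ell)=0$. The map
$$
s\mapsto(m_1,m_2,-m_3,n_1,n_2,-n_3)(\ell-s)
$$
solves the Sadowsky equations, and at $s=0$ it now agrees with the original solution. By uniqueness, $\kappa(\ell-s)=\kappa(s)$ and $\tau(\ell-s)=\tau(s)$.

The framed curve $(y,-d_1,-d_2,d_3)(\ell-s)$ therefore has the same $\kappa$ and $\tau$ as $(y,d)(s)$, and is its image under a rigid motion. Taking $s=\ell/2$, we see that this motion is the half-turn about $y(\ell/2)+\R d_3(\ell/2)$. Taking $s=0$, we see that it fixes $y(0)$ and $d_2(0)$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extended}]
Let $m,n$ be as in Proposition~\ref{EL}. We already know that $\tau$ is continuous. Suppose that no point $s_0$ as in the statement exists. If $N>0$ and $\tau=0$ at some point, then $m_2\neq0$ there. Hence one of the inequalities $\pm\kappa\ge|\tau|$ holds a.e.\ near every point of $\{N>0\}$. The sign is constant on each component of this set, and there the Sadowsky equations hold with $k=\pm N$ and $|\eta|\le1$.

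Let $N(s_1)=0$. By \eqref{balance}, the vector $v=(m_1,m_2,n_3)$ satisfies $|v'|\le C|v|$. Since $N\not\equiv0$, we have $n_3(s_1)\ne0$. Thus $m_2\sim n_3(s_1)(s-s_1)$ and $m_1=O((s-s_1)^2)$. So the zeros of $N$ are isolated, and at each of them $\eta\to0$ and $k$ changes sign.

Since $k$ is antiperiodic, a period consists of an odd number of arches. By Lemma~\ref{onearch} there are at least three. Integrating \eqref{H} over a period gives $2H\ell=E(y,d)$. By Lemma~\ref{arch}\,--\,(iii) we obtain $E(y,d)\ge12\pi(\sqrt2-1)\sqrt{E(y,d)/\ell}$, that is,
$$
\ell\,E(y,d)\ge\frac{144\,\pi^2}{3+2\sqrt2}>24\pi^2 .
$$
On the other hand, let $(\kappa,\tau)$ be equal to $(0,4\pi/\ell)$, $(4\pi/\ell,0)$, $(0,0)$, $(4\pi/\ell,0)$ on four consecutive intervals of length $\ell/4$. This is the band with planar centerline of \cite[Example~6.4]{FHMP}, with different proportions. It belongs to $\cM_0$ and has energy $24\pi^2/\ell$, which contradicts minimality.
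\end{proof}

\section{Regularity of ribbons of positive width}\label{reg}

In this section $u$ is a minimizer of $E_\e$, and we use the notation of Lemma~\ref{ruled} and Proposition~\ref{EL}\,--\,(b). Where $z\ne0$, \eqref{max} and \eqref{G} give $|\xi|<1$ and
\begin{equation}\label{xi}
G'(\xi)=-\frac{2\nu}{z^2},\qquad 2h=\frac{z^2G(\xi)^2}{1-\xi^2}=\frac{k^2}{1-\xi^2}.
\end{equation}
On this set $(\eta,\nu,m_i,n_i)$ solves an analytic system and $\kappa\ne0$. By \eqref{rep} and \eqref{Pi}, on the corresponding rulings $u$ is analytic up to the boundary and $\Pi_u\ne0$. It remains to study the zeros of $z$. The following unique continuation property excludes planar regions.

\begin{lemma}\label{ucp}
Let $z(s_0)=0$, and let $\alpha\in[-1,1]$ be such that $\alpha\nu(s_0)=|\nu(s_0)|$. Then $\beta:=n_3+\alpha m_1/w$ does not vanish at $s_0$.
\end{lemma}

\begin{proof}
Let $\Lambda:=h-\alpha\nu\ge0$. Then $\Lambda(s_0)=0$. We claim that $\Lambda\ge c\,zk$. We may assume that $z\ne0$, in which case
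$$
2\Lambda=z^2\big(G(\xi)+(\alpha-\xi)G'(\xi)\big),\qquad zk=z^2G(\xi).
$$
By linearity in $\alpha$ and by symmetry it suffices to consider $\alpha=1$. The function
$$
\frac{G+(1-\xi)G'}G=\frac1\xi\Big(1-\frac G{1+\xi}\Big)
$$
is continuous on $(-1,1)$, and positive because $G$ is strictly concave and $G(1)=0$. It tends to $1$ as $\xi\to1$ and to $+\infty$ as $\xi\to-1$. This proves the claim.

Consequently $\kappa^2\le|\kappa z|\le zk\le C\Lambda$. By Proposition~\ref{EL} and \eqref{balance},
$$
\Lambda'=\kappa\beta-2\alpha\eta\kappa z/w,\qquad|\beta'|\le C|\kappa| .
$$
Hence $|(\Lambda+\beta^2)'|\le C(\Lambda+\beta^2)$. If $\beta(s_0)=0$, Gronwall's lemma gives $\Lambda\equiv0$. Then $\kappa\equiv0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regularity}]
Let $z$ vanish at a point, which we take as the origin of $s$. At a clamped end the following arguments are one-sided.

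\smallskip
{\it Case 1: $\nu(0)=0$.} Lemma~\ref{ucp} applies to every $\alpha\in[-1,1]$, so that
\begin{equation}\label{small}
|m_1(0)|<w\,|n_3(0)| .
\end{equation}
By \eqref{nuz}, $z$ is bi-Lipschitz near $0$ and $|\nu|\le Cz^2$. By \eqref{xi}, $\xi$ stays in a compact subset of $(-1,1)$.

We take $z$ as the independent variable and set $v=(s,\eta,m_i,n_i)$ and $b=(m_1-2\eta z)/w$. By \eqref{nuz}, $d\nu/dz=-zbG(\xi)/(n_3+b\xi)$. Differentiating $z^2G'(\xi)=-2\nu$, we obtain for $z\ne0$
$$
z\frac{d\xi}{dz}=\Psi(z,\xi,v):=\frac2{G''(\xi)}\Big(\frac{b\,G(\xi)}{n_3+b\xi}-G'(\xi)\Big),\qquad\frac{dv}{dz}=A(z,\xi,v),
$$
where $\Psi$ and $A$ are analytic.

Freeze $b$ and $n_3$ at their values at $0$, and let $\phi(\xi)=bG-(n_3+b\xi)G'$. Then $\phi'=-(n_3+b\xi)G''$ does not vanish, $\phi$ maps $(-1,1)$ onto $\R$, and $\Psi_0:=\Psi(0,\cdot,v(0))=-2\phi/\phi'$. So $\Psi_0$ has a unique zero $\xi_*$, it has the sign of $\xi_*-\xi$, and $\Psi_0'(\xi_*)=-2$.

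It follows that $\xi\to\xi_*$ as $z\to0$. Indeed, $d\xi/d\log|z|=\Psi_0(\xi)+o(1)$. If $|\xi-\xi_*|\ge\delta$ at some $z$ that is small enough in terms of $\delta$, then $\xi$ leaves the above compact set as $\log|z|\to-\infty$.

Thus $\zeta=\xi-\xi_*$ is continuous and $z\,d\zeta/dz+2\zeta=B(z,\zeta,v)$. Here $B$ is analytic, and $B=\partial_\zeta B=0$ at $(0,0,v(0))$. Integrating,
\begin{align*}
\zeta(z)&=\int_0^1t\,B\big(tz,\zeta(tz),v(tz)\big)\,dt,\\
v(z)&=v(0)+z\int_0^1A\big(tz,\xi_*+\zeta(tz),v(tz)\big)\,dt .
\end{align*}
Consider the norm $\sup|\zeta|+C\sup|v-v(0)|$ with $C$ large. On a small ball the right-hand side is a contraction, both among continuous functions on a small real interval and among holomorphic functions on a small disc. The two fixed points agree. Hence $\xi$ and $v$ are analytic in $z$, and therefore in $s$. Since $|\xi_*|<1$, the ruling is regular.

\smallskip
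{\it Case 2: $\nu(0)\ne0$.} Let $\sigma=\sgn\nu(0)$ and $h_0=h(0)=|\nu(0)|$. By \eqref{max}, $\xi\to\sigma$ as $s\to0$. By \eqref{nuz} and Lemma~\ref{ucp}, $z\sim c_0s$ with $c_0\ne0$.

Let $\delta=1-|\xi|$. Then $1/G(\xi)\sim\frac12|\log\delta|$, and $\delta\sim z^2G(\xi)^2/(4h_0)$ by \eqref{xi}. Taking logarithms we find $\log\delta\sim2\log|s|$, hence
\begin{equation}\label{asy}
k\sim\frac{c_0\,s}{\big|\log|s|\big|},\qquad\delta\sim\frac{k^2}{4h_0}.
\end{equation}
By \eqref{Pi}, $\Pi_u$ is continuous near the ruling except at $a=\Phi(0,-\sigma w)$. At the point $x=\Phi(s,-\sigma w)$ we have
$$
|\Pi_u(x)|=\frac{|k|}\delta\sim\frac{4h_0\big|\log|s|\big|}{|c_0s|},\qquad
|x-a|=\Big|\int_0^s\delta\,ds\Big|\sim\frac{c_0^2\,|s|^3}{12h_0\log^2|s|}.
$$
Eliminating $s$ gives the asymptotics in (ii), so the ruling is singular.

For $p>2$ the integral
$$
\int_{-w}^w|\Pi_u\circ\Phi|^p(1+t\eta')\,dt=|k|^p\int_{-w}^w(1+t\xi/w)^{1-p}\,dt
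$$
is comparable to $|k|^p\delta^{2-p}$, hence to $|k|^{4-p}$. By \eqref{asy} this is integrable near $s=0$ if and only if $p<5$.

\smallskip
In both cases the zero of $z$ is isolated. Hence $z$ has finitely many zeros in $[0,\ell]$, and the proof is complete.
\end{proof}

\section{Narrow M\"obius bands}\label{last}

By \eqref{small}, the twisting moment at a regular ruling is smaller than $w|n|$. To prove Theorem~\ref{narrow} we show that forces and moments converge as $\e\to0$, and we compare with Theorem~\ref{extended}.

\begin{proof}[Proof of Theorem~\ref{narrow}]
Let $\e_j\to0$, and let $u_j$ be minimizers on $\cM_{\e_j}$, with energies $E_j$. It suffices to show that, along a subsequence, $u_j$ has a singular ruling and $E_j\ge\min E+c\,\e_j$ for some $c>0$. We attach the index $j$ to the quantities of Section~\ref{equations} associated with $u_j$. Unless stated otherwise, integrals are over $(0,\ell)$. We pass to subsequences without relabeling.

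\smallskip
{\it Step 1: convergence of the energy.} We have
\begin{equation}\label{chain}
\min E\le\int\oQ(\kappa_j,\tau_j)\le\int k_j^2\le\int k_jz_j=E_j,
\end{equation}
and $E_j\to\min E$ by \eqref{recovery}. Hence $(\kappa_j,\tau_j)\rightharpoonup(\kappa,\tau)$ in $L^2$. Up to rigid motions, the framed curves converge uniformly to a minimizer $(y,d)$ of $E$. Let $m$, $n$, $k_\pm$, and $N$ be associated with this minimizer, and set
$$
\zeta_j=\frac{m_2+\eta_jm_1}{1+\eta_j^2}.
$$
Since $k_++k_-=m_2$ and $4k_+k_-=-m_1^2$, we have $(m_1-2\eta_j\zeta_j)^2=4(k_+-\zeta_j)(\zeta_j-k_-)$. Thus $\zeta_j\in[k_-,k_+]$ and
\begin{equation}\label{alg}
(m_1-2\eta_j\zeta_j)^2\le4(N^2-\zeta_j^2).
\end{equation}
By \eqref{N}, $\int k_j\zeta_j=\int(\tau_jm_1+\kappa_jm_2)\to\int N^2=\min E$. Therefore
\begin{equation}\label{defect}
\int\Big(k_j(z_j-k_j)+(k_j-\zeta_j)^2+(N^2-\zeta_j^2)\Big)=\int\big(k_jz_j-2k_j\zeta_j+N^2\big)\to0 .
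\end{equation}
The three terms on the left are nonnegative, so each tends to zero in $L^1$. Hence $k_j^2\to N^2$ and $k_j(z_j-\zeta_j)\to0$ in $L^1$. Using \eqref{alg}, together with $|\kappa_j|\le|k_j|$ and $2|\eta_j\kappa_j|\le|k_j|$, we also get $\kappa_j(2\eta_jz_j-m_1)\to0$ in $L^1$. By the definition of $z_j$ and by \eqref{nuz}, the last two limits read
\begin{equation}\label{two}
\tau_j(m_1^j-m_1)+\kappa_j(m_2^j-m_2)\to0,\qquad w_j\nu_j'+\kappa_j(m_1^j-m_1)\to0\qquad\text{in }L^1 .
\end{equation}

\smallskip
{\it Step 2: convergence of the multipliers.} Let $A_j=1+|m^j(0)|+|n^j|$. Since $\nu_j\eta_j$ is periodic and $\tau_j\eta_jz_j\ge0$,
$$
\int h_j=\frac{E_j}2+\int w_j\nu_j\eta_j'=\frac{E_j}2-\int\tau_j(2\eta_jz_j-m_1^j)\le CA_j .
$$
As $h_j+n_1^j$ is constant, we deduce that $|\nu_j|\le h_j\le CA_j$. Thus $w_j\nu_j/A_j\to0$ uniformly.

We may assume that $1/A_j\to\alpha$, that $n^j/A_j\to\tilde n$, and that $m^j/A_j\to\tilde m$ uniformly. Then $\tilde m'=\tilde n\times d_1$ and $\alpha+|\tilde m(0)|+|\tilde n|=1$. We divide \eqref{two} by $A_j$ and pass to the limit in the sense of distributions. This gives $\tilde m_i=\alpha m_i$ for $i=1,2$, a.e.\ on $\{\kappa\ne0\}$. By Lemma~\ref{rigid}, $\tilde m=\alpha m$ and $\tilde n=\alpha n$. Hence $\alpha>0$, and
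$$
n^j\to n,\qquad m^j\to m\ \text{ uniformly},\qquad k_j^2\le z_j^2\le2h_j\le C .
$$
The functions $h_j$ converge uniformly along a subsequence, because $h_j+n_1^j$ is constant. Their limit is at least $N^2/2$.

\smallskip
{\it Step 3: the singular ruling.} Let $s_0$ be given by Theorem~\ref{extended}. Since $\tau(s_0)\ne0$, we have $m_1(s_0)\ne0$. Let $J$ be a compact interval centered at $s_0$, of length less than $\ell$, on which $m_1\ne0$.

We claim that $z_j$ vanishes somewhere in $J$ for large $j$. Otherwise $k_j$ has a fixed sign on $J$ along a subsequence, say $k_j>0$. By \eqref{defect} and \eqref{alg} we may assume that, a.e.\ in $J$,
$$
k_j\to N,\qquad\zeta_j\to N,\qquad\eta_j\to\frac{m_1}{2N}\in[-1,1].
$$
Then $\kappa\ge|\tau|$ a.e.\ in $J$. Similarly, $k_j<0$ leads to $\kappa\le-|\tau|$. Both contradict the choice of $s_0$.

For large $j$ we have $|m_1^j|>w_j|n^j|$ on $J$. Thus \eqref{small} fails at every zero of $z_j$ in $J$, and the corresponding ruling is singular.

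\smallskip
{\it Step 4: the energy gap.} Let $\delta=\frac15\min_JN$. For large $j$ we have $2h_j\ge16\delta^2$ on $J$, and $|z_j|\ge|k_j|>2\delta$ at some point of $J$. By \eqref{nuz}, $|z_j'|\le C/w_j$. Since $z_j$ vanishes in $J$, the set $\{s\in J:\delta\le|z_j|\le2\delta\}$ has measure at least $cw_j$.

On this set \eqref{xi} gives $4\le G(\xi_j)^2/(1-\xi_j^2)\le C$. The function $G^2/(1-\xi^2)$ equals $1$ at $0$ and diverges at $\pm1$, so $c\le|\xi_j|\le1-c$ there. By \eqref{chain},
\[
E_j-\min E\ge\int_Jk_j(z_j-k_j)\,ds=\int_Jz_j^2\,G(\xi_j)\big(1-G(\xi_j)\big)\,ds\ge c\,\e_j .\qedhere
\]
\end{proof}

\end{document}
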